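\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\par\noindent{\em #1}. }{\hfill$\square$\par\medskip}
\newcommand{\wdeg}{\mathop{\rm wdeg}\nolimits}
\newcommand{\pdeg}{\mathop{\rm pdeg}\nolimits}
\newcommand{\br}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Dimensions and weight multiplicities of modular\\ representations of the special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimension of every irreducible representation of $SL_n$ in characteristic $p$ up to a bounded power. The bound is independent of $n$, $p$ and the highest weight. Every $p$-restricted irreducible module $L$ is shown to occur in the reduction of a complex irreducible module of dimension at most $(\dim L)^C$, with $C$ an absolute constant. The maximal weight multiplicity of $L$ is determined up to a power depending only on $p$. In an inductive system it grows either at most polynomially or at least exponentially.
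\end{abstract}

\section{Introduction}

Throughout, $K$ is an algebraically closed field of characteristic $p>0$ and $G_n=SL_n(K)$. The fundamental weights are $\omega_1,\dots,\omega_{n-1}$, and $\omega_0=\omega_n=0$. For a dominant weight $\lambda=\sum a_k\omega_k$, the symbols $L(\lambda)$ and $V(\lambda)$ denote the simple module and the Weyl module, $\lambda^*$ is the dual weight, and $\pdeg\lambda=\sum ka_k$. We call $\lambda$ {\em restricted} if all $a_k<p$. The largest weight multiplicity of a module $M$ is $\wdeg M$. We write $x\ll y$ if $x\le Cy$ for an absolute constant $C$, and $x\asymp y$ if $x\ll y\ll x$. In $x\ll_p y$ the constant may depend on $p$.

The modules with the smallest weight multiplicities are known. Put
\[
\Omega_p=\{0,\ \omega_k,\ (p-1-a)\omega_k+a\omega_{k+1}\mid 0\le k<n,\ 0\le a<p\}.
\]

\begin{theorem}[\cite{Se,ZS}]\label{thin}
Let $n\ge5$ and $\lambda=\sum p^j\lambda^{(j)}$ with all $\lambda^{(j)}$ restricted. Then $\wdeg L(\lambda)=1$ if and only if all $\lambda^{(j)}\in\Omega_p$.
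\end{theorem}

Baranov, Osinovskaya and Suprunenko \cite{BOS} described the restricted modules whose weight multiplicities are less than about $\sqrt n/p$. Behind their work lies a general question: how large are $L(\lambda)$ and its weight spaces? The characters can be expressed through $p$-Kazhdan--Lusztig polynomials \cite{RW,So}, but these expressions involve cancellation and do not show the size of the answer. Modules of dimension at most a small power of $n$ are listed in \cite{Lu,Ma}. The lower bounds of \cite{GLT} count weights. Bezrukavnikov and Losev \cite{BL} find the degree of growth in $p$ when the group is fixed and $p\to\infty$. For symmetric groups see \cite{KMT}.

Weyl's formula for $\lambda$ itself can be wrong by an unbounded power. For even $n\ge p$ and $\lambda=(p-1)\omega_{n/2}$ one has $\dim L(\lambda)\le p^n$, whereas $\dim V(\lambda)\ge e^{(p-1)n/8}$. Our main result says that Weyl's formula for another weight always gives the right order.

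\begin{theorem}\label{lift}
There is an absolute constant $C$ with the following property. For all $n$ and $p$ and every restricted weight $\lambda$ of $G_n$, the module $L(\lambda)$ is a composition factor of a Weyl module $V(\mu)$ with
\[
\dim V(\mu)\le(\dim L(\lambda))^C.
\]
\end{theorem}

The modules $L(p^j\omega_1)$ show that $\lambda$ must be restricted here.

The proof gives a formula, for which we need some notation. Put
\[
f(x)=f_n(x)=x\log(1+n/x)+n\log(1+x/n),\qquad f(0)=0.
\]
Write a restricted weight as $\lambda=(\lambda_1,\dots,\lambda_n)$ with $a_k=\lambda_k-\lambda_{k+1}$. The indices $1,\dots,n$ are called {\em rows}, and $\bar k=\min(k,n-k)$. Set $x_i=\lambda_i-i$. For $i<j$ let $\br ij$ be the element of $\{1,\dots,p\}$ congruent to $x_i-x_j$ modulo $p$. A set of rows $i_1<\dots<i_s$ is {\em tame} if
\[
\br{i_1}{i_2}+\dots+\br{i_{s-1}}{i_s}\le p.
\]
An interval $I$ of rows is {\em wound} if each of its tame subsets omits at least $|I|/100$ rows. Let $\rho(i)$ be the least size of a wound interval containing $i$, or $\infty$ if there is none. Put
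\[
d(i)=\min(i,n+1-i),\qquad r(i)=10^{-6}\min(d(i),p),
\]
\[
v(i)=f\bigl(p\,d(i)/\rho(i)\bigr)\ \text{ if }\rho(i)\le30r(i),\qquad v(i)=0\ \text{ otherwise}.
\]
Divide the rows into consecutive {\em segments}, the segment starting at $i$ having $\lceil r(i)\rceil$ rows. In each segment take the first row at which $v$ is least. Two successive rows $c<c'$ so chosen form a {\em block}, with parameters $d=d(c)$ and $r=r(c)$. The block is {\em small} if $r<1000$, and {\em large} otherwise. Set
\[
\theta(c,c')=\begin{cases}
\sum_{c\le k<c'}f(\bar ka_k)&\text{for a small block},\\
t\,f(dN/t)&\text{for a large block},
\end{cases}
\]
where $N=\max(0,\br c{c'}-(c'-c))$ and $t=\min(N,r)$. For $N=0$ the second expression is $0$. Finally,
\[
\Theta(\lambda)=\sum_i v(i)+\sum_{\text{blocks}}\theta(c,c').
\]

\begin{theorem}\label{formula}
For all $n$, $p$ and restricted $\lambda$ one has $\log\dim L(\lambda)\asymp\Theta(\lambda)$.
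\end{theorem}

By Steinberg's tensor product theorem, $\log\dim L(\sum p^j\lambda^{(j)})\asymp\sum\Theta(\lambda^{(j)})$, so all simple modules are covered. Largest tame subsets can be found by dynamic programming. Hence $\log\dim L(\lambda)$ can be computed within a constant factor in polynomial time. The simplest case reads
\begin{equation}\label{example}
\log\dim L(a\omega_k)\asymp t\,f(ak/t),\qquad t=\min(a,\,k,\,p-a),
\end{equation}
for $0<a<p$ and $k\le n/2$.

\begin{corollary}\label{bulk}
There is an absolute constant $C$ such that $\log\wdeg L(\lambda)\asymp\Theta(\lambda)$ whenever $\lambda$ is restricted and $\dim L(\lambda)\ge p^{Cn}$.
\end{corollary}

For smaller modules the weight multiplicities behave differently from the dimension. Consider decompositions $\lambda=\tau+\mu+\nu$ with $\tau\in\Omega_p$ and dominant $\mu=\sum b_k\omega_k$, $\nu=\sum b'_k\omega_k$. Attach to each the number
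\[
\prod_k\binom Nk^{b_k}\binom nk^{b'_k},\qquad N=\min(n,\pdeg(\tau+\mu)).
\]
Let $w(\lambda)$ be the least such number over the decompositions of $\lambda$ and of $\lambda^*$.

\begin{theorem}\label{wdeg}
There is $c(p)>0$ such that $w(\lambda)^{c(p)}\le\wdeg L(\lambda)\le w(\lambda)$ for all $n\ge5$ and all restricted $\lambda$.
\end{theorem}

An {\em inductive system} is a sequence of finite nonempty sets $\Phi_n$ of simple $G_n$-modules such that $\Phi_n$ is the set of composition factors of the restrictions of the members of $\Phi_{n+1}$. Those with bounded weight multiplicities are classified in \cite{BOS}.

\begin{corollary}\label{systems}
For an inductive system, $\max\{\wdeg M\mid M\in\Phi_n\}$ is either bounded by a polynomial in $n$, or exceeds $e^{cn}$ for some $c>0$ and all large $n$.
\end{corollary}

We treat only type $A$ and do not optimize the constants. We do not know whether $c(p)$ can be replaced by an absolute constant after a suitable change of $w(\lambda)$.

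Several ingredients have earlier sources. Section 2 uses the classical lowering operators, as does Kleshchev's work on modular branching \cite{Kl}. Section 3 adapts the Gelfand--Tsetlin degeneration of minors (see \cite{KM}) to the contravariant form. The idea of Section 4 resembles the local tests for monotonicity in \cite{E}. The basic weights of Section 5 are the completely splittable ones of \cite{KCS,MP}.

\section{Notation and preliminaries}

We regard $L(\lambda)$ as a $GL_n(K)$-module when convenient. A summand $\omega_k$ of a dominant weight is called a {\em column} of {\em level} $k$ and {\em depth} $\bar k$. Level $k$ lies between the rows $k$ and $k+1$, and $\br k{k+1}=a_k+1$ for restricted $\lambda$.

The function $f_u(x)$ is homogeneous of degree one in $(u,x)$. It is increasing, concave and unbounded in each variable. Thus $f(Cx)\le Cf(x)$ for $C\ge1$, and $mf(x/m)$ increases with $m$. For positive integers,
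\begin{equation}\label{binom}
\tfrac12f_u(x)\le\log\tbinom{u+x}{x}\le f_u(x).
\end{equation}

Any sequence of residues $\lambda_i$ modulo $p$ defines a restricted weight. We use two {\em moves} on such sequences.
\begin{itemize}
\item[(D)] Delete a row $b$.
\item[(L)] Given rows $a<b$ and $s\ge1$ with $\br au>s$ for all $a<u\le b$, subtract $s$ from $\lambda_a$ and delete the row $b$.
\end{itemize}
A move is {\em within} an interval if the rows involved lie in it. Such a move changes no bracket $\br ij$ inside a disjoint interval.

\begin{lemma}\label{moves}
A move increases neither $\dim L(\lambda)$ nor $\wdeg L(\lambda)$.
\end{lemma}

\begin{proof}
Let $H=GL_{n-1}(K)$ correspond to the rows other than $b$. It suffices to find a nonzero $H$-primitive vector in $L(\lambda)$ of weight $\lambda$ for (D), or of weight $\lambda-s(\varepsilon_a-\varepsilon_b)$ for (L). Such a vector gives a composition factor for $H$, and Steinberg's theorem lets us pass to its restricted part. For (D) take the highest weight vector $v^+$.

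For (L), work first over $\mathbb C$. Let $z$ be the lowering operator for the rows $a,\dots,b$ that changes weights by $\varepsilon_b-\varepsilon_a$. We use the following facts \cite[Section 2]{Mo}. The operator $z$ is an integral polynomial in the matrix units. The vectors $z^hv^+$ are primitive for the subalgebra of the rows $a,\dots,b-1$. Moreover
\[
E_{ab}\,z^hv^+=h\prod_{a<u\le b}(x_a-x_u-h)\cdot z^{h-1}v^+.
\]
For $1\le h\le s$ the scalar is prime to $p$. So $z^sv^+$ has nonzero image in $L(\lambda)$. The remaining positive root subgroups of $H$ fix this image, because its weight differs from $\lambda$ only by roots of the interval $[a,b]$.
\end{proof}

\section{A lower bound for the characters}

A {\em cell} is a pair $(i,j)$ of positive integers with $i+j\le n$; its level is $i+j-1$. An {\em array} assigns to each cell a nonempty integer interval $B(i,j)=[\alpha(i,j),\beta(i,j)]\subset[1,n]$. We require, whenever the cells exist,
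\begin{equation}\label{array}
\beta(i,j)\le\alpha(i+1,j),\quad \beta(i,j+1)\le\alpha(i,j),\quad \beta(i,j+1)<\alpha(i+1,j).
\end{equation}
Let $h_a$ be the complete symmetric polynomial of degree $a$.

\begin{proposition}\label{char}
Let $\lambda$ be restricted with $\lambda_n=0$. For every array, the character of $L(\lambda)$ is coefficientwise at least
$\prod_{(i,j)}h_{a_{i+j-1}}(T_c:c\in B(i,j))$.
\end{proposition}

\begin{proof}
Let $X,Y$ be $n\times n$ matrices of indeterminates and let $\Delta_k$ be the $k$th leading principal minor. The matrix coefficient of $L(\lambda)$ at the highest weight vector is $\prod\Delta_k^{a_k}$. Put $P=\prod\Delta_k(XY^t)^{a_k}$. Form the matrix of coefficients of $P$, with rows indexed by monomials in $X$ and columns by monomials in $Y$. Expand the action of $XY^t$ in a weight basis. This shows that the rows of column multidegree $\mu$ have rank at most $\dim L(\lambda)^\mu$.

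Assign real degrees to the variables, and let $P_0$ be the part of $P$ of least degree. A nonzero minor of the coefficient matrix of $P_0$ equals the corresponding minor for $P$. So the rank bound holds for $P_0$ too.

We choose the degrees as follows. Fix $1\le j,c<n$, and let $i_0$ be the least $i$ with $\beta(i,j)>c$. Put $\gamma(j,c)=n+j$ if there is no such $i$. Otherwise put $\gamma(j,c)=i_0$ if $\alpha(i_0,j)\le c$, and $\gamma(j,c)=i_0-1+j/n$ if $\alpha(i_0,j)>c$. By (\ref{array}), $\gamma(j,c)-i$ is negative for $c<\alpha(i,j)$, zero for $\alpha(i,j)\le c<\beta(i,j)$, and positive for $c\ge\beta(i,j)$. Also $\gamma(j,c)$ is strictly increasing in $j$. Indeed, $i_0$ weakly increases with $j$, and if it is the same for $j$ and $j+1$, then $\alpha(i_0,j)>c$. Set
\[
\deg X_{ic}=-ic,\qquad \deg Y_{jc}=\sum_{e<c}\gamma(j,e).
\]
Then $\deg X_{ic}Y_{jc}$, as a function of $c$, is least exactly on $B(i,j)$.

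Expand $\Delta_k(XY^t)$ by the Cauchy--Binet formula. On the columns $c_1<\dots<c_k$, the unique lowest term of the $X$-minor is $\prod X_{i,c_i}$, and that of the $Y$-minor is $\pm\prod Y_{k+1-i,c_i}$. By the last inequality in (\ref{array}), any choice of $c_i\in B(i,k+1-i)$ is increasing. Hence
\[
P_0=\pm\prod_{(i,j)}\Bigl(\sum_{c\in B(i,j)}X_{ic}Y_{jc}\Bigr)^{a_{i+j-1}}.
\]
A term of the expansion is a choice of a multiset of size $a_{i+j-1}$ in each $B(i,j)$. Its coefficient is nonzero since all $a_k<p$. By the first two inequalities in (\ref{array}), the choice can be recovered from its $X$-monomial, and also from its $Y$-monomial. So the coefficient matrix has at most one nonzero entry in each row and column. Counting these entries proves the proposition.
\end{proof}

We need one family of arrays. For integers $q,m\ge0$ put $\phi(i,j)=\lfloor mi/(i+j)\rfloor$ and
\[
\alpha_0=q+i-j+\phi(i,j),\qquad \beta_0=q+i-j+1+\min(\phi(i+1,j),\phi(i,j-1)).
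\]
These satisfy (\ref{array}), and so do the functions $i$ and $n+1-j$, each taken as both endpoints. Applying $z\mapsto\min(\max(z,i),n+1-j)$ to $\alpha_0$ and $\beta_0$ therefore gives an array. For a cell of level $k$ with $j\le q$ and $q+i+m\le n$, this operation changes nothing, and
\begin{equation}\label{width}
\beta-\alpha\ge\max\Bigl(1,\frac{m\min(i,j)}{(k+1)(k+2)}\Bigr).
\end{equation}

\begin{corollary}\label{simple}
For restricted $\lambda$ one has $\sum_kf(\bar ka_k)\ll\log\dim L(\lambda)$.
\end{corollary}

\begin{proof}
For $n<30$ use $\dim L(\lambda)\ge a_k+1$. Otherwise take $q=\lfloor2n/5\rfloor$ and $m=\lfloor n/5\rfloor$. At a level $k\le n/2$, at least $k/2$ cells have $\min(i,j)\ge(k+1)/4$. For these, $i,j\le2n/5$, so (\ref{width}) gives $\beta-\alpha\ge\max(1,n/(72k))$. By (\ref{binom}), this level contributes at least $\frac k4f_{n/(72k)}(a_k)\gg f(ka_k)$ to the logarithm of the product in Proposition \ref{char}. For $k>n/2$ use $\lambda^*$.
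\end{proof}

\begin{corollary}\label{two}
If $\lambda$ is restricted, $k'\ge k+2$ and $a_ka_{k'}\ne0$, then $\wdeg L(\lambda)\ge2^{t-1}$, where $t=\min(k,n-k')$.
\end{corollary}

\begin{proof}
We may assume that $k'-k$ is even. If it is odd, replace $k'$ by $k+2$ when $a_{k+2}\ne0$, and delete the row $k+2$ otherwise. Take $q=\lfloor n/2\rfloor$ and $m=0$. Both levels then contain the intervals $[q+e,q+e+1]$ for all $e\in[2-t,t-1]$ with $e\equiv k+1\pmod2$. These are $t-1$ disjoint intervals. So the character is at least a monomial times $\prod_e(T_{q+e}+T_{q+e+1})^2$, which has a coefficient $2^{t-1}$.
\end{proof}

\section{Tame sets of rows}

The sum defining tameness is congruent to $\br{i_1}{i_s}$ modulo $p$. Hence a set is tame if and only if $\br ij+\br jk=\br ik$ for all its triples $i<j<k$.

Attach to the row $i$ the point $x_i+i/(n+1)$ of the circle $\mathbb R/p\mathbb Z$. A set is tame if and only if its points are met in their order on going once downwards around the circle. So whether an interval is wound depends only on the {\em cyclic order} of its points.

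\begin{lemma}\label{triple}
Let $i<j<k$ be rows with $i-(k-i)\ge1$ and $k+(k-i)\le n$. If $\{i,j,k\}$ is not tame, then one of its elements lies in a wound interval of size at most $3(k-i)$.
\end{lemma}

\begin{proof}
Suppose there is no such interval. For a power $s$ of $2$, split $\{i,j,k\}$ into {\em $s$-clusters} by cutting at the distances greater than $2s$. The {\em $s$-flanks} of a cluster are the $s$ rows before it and the $s$ rows after it. We show, for $s<k-i$, that every $s$-cluster lies in a tame set containing at least half of each $s$-flank. The lemma follows on taking the least $s$ with $2s\ge k-i$. All intervals used below have size at most $3(k-i)$ and contain a cluster, so they are not wound.

For $s=1$, the interval spanned by a cluster and its flanks has at most $7$ rows, so it is tame.

Now consider a $2s$-cluster. With its flanks it spans at most $13s$ rows. This interval has a tame subset $S$ omitting fewer than $s/4$ rows. Take an $s$-cluster inside it, with its tame set $S'$. Each of its $s$-flanks contains a row of $S\cap S'$; call these $u<u'$. Replace $S\cap[u,u']$ by $S'\cap[u,u']$. In both sets the brackets between $u$ and $u'$ add up to $\br u{u'}$, so the new set is tame. Do this for every $s$-cluster inside the $2s$-cluster; the intervals concerned are disjoint. The resulting set contains the $2s$-cluster and at least $s+s/2-s/4$ rows of each of its $2s$-flanks.
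\end{proof}

Let $d,r$ be the values of $d(i),r(i)$ at the first row of a segment. We shall use without comment that, within distance $1000r$ of the segment, $d(i)$ and $r(i)$ differ from $d$ and $r$ by a factor of at most $1.01$. In particular $c'-c\le3r$ for a large block.

\section{Upper estimates for dimensions}

For a dominant weight $\xi$, let $\ell(\xi)$ be the least value of $\log\dim V(\mu)$ over the Weyl modules having $L(\xi)$ as a composition factor. Clearly $\ell(\xi^*)=\ell(\xi)$. Also
\[
\ell(\xi+\xi')\le\ell(\xi)+\ell(\xi'),
\]
because $L(\xi+\xi')$ occurs in $L(\xi)\otimes L(\xi')$, and a product of Weyl characters is a sum of Weyl characters.

\begin{lemma}\label{cost}
Let $\xi$ be a restricted weight with $N$ columns. Suppose that their levels lie among $M$ consecutive integers, and are all at most $d$ or all at least $n-d$.
\begin{itemize}
\item[(i)] $\ell(\xi)\le\min(Nf(d),\,df(N))$.
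\item[(ii)] If $m=p-N\ge1$ and the levels differ by at most $m$, then $\ell(\xi)\le mf(Nd/m)$.
\item[(iii)] If $N$ is within $M$ of a multiple of $p$, then $\ell(\xi)\ll Mf(d(1+N/M))$.
\end{itemize}
\end{lemma}

\begin{proof}
By duality assume that the levels are at most $d$, and view $\xi$ as a partition with $\xi_n=0$. For any partition $\mu$, the number $\dim V(\mu)$ is at most the product of the dimensions of the symmetric powers of degrees $\mu_i$. So
\begin{equation}\label{rows}
\log\dim V(\mu)\le\sum f(\mu_i).
\end{equation}
Part (i) follows from this and from $\log\binom nk\le f(k)$.

(ii) The conjugate partition $\pi$ of $\xi$ is $p$-regular and has $N$ parts. Let $\mu$ be its Mullineux conjugate, so that $D^\mu\cong D^\pi\otimes{\rm sgn}$ for the symmetric group. If the $p$-rim of $\pi$ has $e$ nodes, then $\mu$ has $e-N$ parts when $p\mid e$, and $e-N+1$ parts otherwise \cite{FK}. Here $\pi_1-\pi_N+N\le p$, so the first $p$-segment of the rim reaches the last row of $\pi$. Thus $e\le p$, and $\mu$ has at most $m$ parts.

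The Schur functor gives $[V(\mu):L(\xi)]=[S^\mu:D^\pi\otimes{\rm sgn}]=1$ in large rank. Then $\mu$ dominates $\xi$, so it has at most $n$ parts, and the multiplicity is the same for $GL_n$ \cite[Chapter 6]{Gr}. Now use (\ref{rows}), the concavity of $f$, and $|\mu|=|\xi|\le Nd$.

(iii) Order the columns by level and divide them into consecutive groups of $p$, the last possibly incomplete. If an incomplete group has at most $M$ columns, set them aside. Every other group has $p-h$ columns, where $h\le M$ for an incomplete group and $h=0$ for the rest.

Let $e$ be the difference between the extreme levels of a group, and put $m=\max(e,h)$. Then $m\ge1$, since $\xi$ is restricted. Set aside at most $e$ columns of the group so that $\max(0,p-m)$ remain. Part (ii) applies to what remains. The numbers $e$ add up to at most $M$. So at most $2M$ columns are set aside in all, and $\sum m\le2M$. By (i), (ii) and concavity, $\ell(\xi)\le2Mf(d)+2Mf(Nd/(2M))$.
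\end{proof}

The {\em levels of a block} $(c,c')$ are $c,\dots,c'-1$. For a large block they are all at most $2d$ or all at least $n-2d$. If a restricted weight $\xi$ has $N\ge1$ columns, all on the levels of a large block, then
\begin{equation}\label{crude}
\ell(\xi)\ll t\,f(dN/t),\qquad t=\min(N,r).
\end{equation}
Indeed, Lemma \ref{cost}(i) gives this if $N\le r$ or $d\le p$. Otherwise $r\asymp p$, and we use Lemma \ref{cost}(iii) with $M=p$.

\begin{proposition}\label{upper}
For restricted $\lambda$ one has $\ell(\lambda)\ll\Theta(\lambda)$.
\end{proposition}

\begin{proof}
For a block $(c,c')$, let $\xi^0$ be the sum of the columns of $\lambda$ on its levels. It suffices to show that $\ell(\xi^0)\ll\theta(c,c')+\sum v(i)$, the sum being over the two segments containing $c$ and $c'$. For a small block $\min(p,\bar k)\ll1$, so $\ell(a_k\omega_k)\ll f(\bar ka_k)$ by Lemma \ref{cost}(i). Assume that the block is large, and put $m=c'-c$.

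For $0<\sigma\le m$ let $Q(\sigma)=\{i\in[c,c']\mid\rho(i)\ge4\sigma\}$. By Lemma \ref{triple}, a subset of $Q(\sigma)$ of diameter at most $\sigma$ is tame. Suppose that $i_0<\dots<i_u$ lie in $Q(\sigma)$ and $M=i_u-i_0>\sigma$. Cutting $[i_0,i_u]$ into at most $2M/\sigma$ pieces of length at most $\sigma$, we get
\begin{equation}\label{turns}
\br{i_0}{i_1}+\dots+\br{i_{u-1}}{i_u}\le4pM/\sigma.
\end{equation}

Put $\sigma^*=\min(m,\rho(c)/4,\rho(c')/4)$. Choose $\frac12=\sigma_0<\dots<\sigma_s=\sigma^*$ so that $F_j=f(pd/\sigma_j)$ satisfies $F_j=F_{j-1}/2$ for $j<s$, and $F_s\ge F_{s-1}/2$. Write $Q_j=Q(\sigma_j)$. These sets decrease and contain $c$ and $c'$. Wound intervals have at least three rows, so $Q_0=[c,c']$. For $i<i'$ put
\[
e(i,i')=\max(0,\br i{i'}-(i'-i)).
\]
We construct $\xi^j$ from $\xi^{j-1}$ by removing columns. The requirement is that $\xi^j$ has exactly $e(i,i')$ columns on the levels $i,\dots,i'-1$ whenever $i<i'$ are successive in $Q_j$. This holds for $j=0$.

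Let $i<i'$ be successive in $Q_j$ but not in $Q_{j-1}$. Put $M=i'-i\ge2$, and let $i=i_0<\dots<i_u=i'$ be the elements of $Q_{j-1}$ in $[i,i']$. Write
\[
S=\sum_h\br{i_{h-1}}{i_h}=\br i{i'}+qp,\qquad q\ge0.
\]
The number of columns of $\xi^{j-1}$ on these levels lies between $\max(0,S-M)$ and $S$. So it is at least $e(i,i')$. Remove the excess, say $N$ columns. Then $|N-qp|\le M$. If $M\le\sigma_{j-1}$, then $q=0$ by tameness; otherwise (\ref{turns}) applies. In either case $N\le5pM/\sigma_{j-1}$. By Lemma \ref{cost}(iii), the weight removed has $\ell\ll MF_{j-1}\ll(M-1)F_j$. Here $M-1$ counts the rows between $i$ and $i'$, and none of them is in $Q_j$. Therefore
\[
\ell(\xi^0-\xi^s)\ll\sum_{i\in[c,c']}\ \sum_{j:\ i\notin Q_j}F_j\ll\sum_{i\in[c,c']}v(i).
\]
For the last step, the inner sum is at most three times its first term $F_j$, and $\rho(i)<4\sigma_j\le12r$ gives $F_j\ll v(i)$.

It remains to estimate $\ell(\xi^s)$. If $\sigma^*=m$, then $Q_s$ is tame. Since $e(i,i')\le\br i{i'}-1$, the weight $\xi^s$ has at most $e(c,c')+|[c,c']\setminus Q_s|$ columns. By (\ref{crude}), up to $e(c,c')$ of them contribute $\ll\theta(c,c')$. Each further column contributes at most $f(2d)$, and $f(2d)\ll v(i)$ for every $i\in[c,c']\setminus Q_s$.

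If $\sigma^*<m$, then $\xi^s$ has at most $12pr/\sigma^*$ columns by (\ref{turns}). So (\ref{crude}) gives
\[
\ell(\xi^s)\ll rf(pd/\sigma^*)\ll r\max(v(c),v(c')).
\]
As $v$ attains its minimum on the two segments at $c$ and $c'$, this is $\ll\sum v(i)$.
\end{proof}

\section{Lower estimates for dimensions}

Corollary \ref{simple} sees only the brackets of adjacent rows. We use moves to produce many large brackets of this kind. Wound intervals of different sizes may be nested, so the moves made for a large one must preserve the smaller ones inside it.

\begin{lemma}\label{spread}
Let $I$ be an interval of $m$ rows, and let $F$ be the union of some disjoint subintervals, called protected. Let $g\ge2$ and $z$ be integers, and let $y_i\in[0,p-1]$ be the residue of $x_i-z$. Call $i\in I\setminus F$ free if $gm<y_i<p-m$. Assume that every set of free rows along which $y_i$ strictly decreases omits at least $t\ge1$ free rows. Then there is a sequence of moves within $I$ such that:
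\begin{itemize}
\item[(a)] no row of $F$ is deleted, and each protected interval keeps its cyclic order;
\item[(b)] at least $t/2-2|F|-1$ pairs of adjacent surviving rows of $I\setminus F$ have bracket at least $g$.
\end{itemize}
\end{lemma}

\begin{proof}
The {\em position} of a row is the current residue of $x_i-z$ in $[0,p-1]$. Deleting a row adds $1$ to the positions of the later rows and does not affect the earlier ones. We scan $I$ in increasing order and delete only the row being scanned. So a free row, when scanned, has position between $gm$ and $p$ exclusive, and a protected interval is reached with its cyclic order intact. We compare rows by position, and among rows of equal position the earlier one counts as lower.

Give the rows of $I$ the {\em targets} $gm,g(m-1),\dots,g$ in this order. On reaching a protected interval, permute the targets of its rows so that lower rows have smaller targets. A scanned row is {\em settled} if its position is at most its target. The unsettled free rows are kept on a stack, along which positions strictly decrease.

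When a row $b$ is scanned, proceed as follows. If it is protected, do nothing. If it is neither protected nor free, delete it. If it is free, and the stack is empty or the top row $a$ of the stack has greater position than $b$, put $b$ on the stack.

In the remaining case, let $u$ be the lowest unsettled row in $[a,b)$. It is either $a$ or a protected row, and its position is at most that of $b$. Use (L) to lower $u$ to its target, deleting $b$. If $u=a$, remove it from the stack.

To justify this move, consider a row $u'\in(u,b]$ whose position is less than that of $u$. It is settled. Its target is less than that of $u$: this is clear if the two rows are not in the same protected interval, and otherwise it follows from the choice of targets. So no row of $(u,b]$ has its position in the range through which $u$ is lowered, and (L) applies. If $u$ is protected, all lower rows of its protected interval are settled and have smaller targets. So they remain lower than $u$, and the order on that interval is preserved. This proves (a).

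Along the final stack the original $y_i$ also strictly decrease, since later rows have been raised at least as much as earlier ones. So at least $t$ free rows have been lowered or deleted. If $h$ free rows were lowered, at most $h+|F|$ were deleted, whence $h\ge(t-|F|)/2$. With at most $|F|+1$ exceptions, a lowered free row is followed by a surviving free row. If that row was lowered too, the bracket is a difference of targets. Otherwise it is on the stack, and the bracket exceeds the target of the first row. In both cases the bracket is at least $g$.
\end{proof}

For a segment $\Sigma$ with parameters $d,r$, let $\Sigma^+$ be the set of rows within distance $100r$ of it. We say that $\Sigma$ {\em yields} $w$ if some moves within $\Sigma^+$ produce distinct pairs of adjacent rows of $\Sigma^+$ whose brackets $b_1,b_2,\dots$ satisfy $\sum f(d(b_j-1))\ge w$.

\begin{lemma}\label{local}
If each segment $\Sigma$ yields $w_\Sigma$, then $\sum w_\Sigma\ll\log\dim L(\lambda)$.
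\end{lemma}

\begin{proof}
Number the segments consecutively and keep one residue class modulo a sufficiently large absolute constant. Then the sets $\Sigma^+$ are disjoint, and two successive ones are separated by at least as many rows as either contains. Perform the moves in all of them. The resulting weight has $n'\gg n$ rows. Before and after each $\Sigma^+$ at least half of the rows survive, so the pairs produced in $\Sigma^+$ lie at levels of depth $\gg d$. Apply Lemma \ref{moves} and Corollary \ref{simple}, using the homogeneity of $f_n(x)$, and add over the residue classes.
\end{proof}

\begin{proposition}\label{lowerv}
$\sum_iv(i)\ll\log\dim L(\lambda)$.
\end{proposition}

\begin{proof}
Fix a segment $\Sigma$. List the wound intervals of size at most $31r$ that meet $\Sigma$, in order of increasing size. We go through the list, selecting some intervals $I$ and attaching to each an interval $\hat I\supset I$. Let $F(I)$ be the union of the intervals $\hat J$ already constructed that meet $I$. Select $I$ if $|F(I)|\le|I|/2000$, and then put $\hat I=I\cup F(I)$. By induction, each earlier $\hat J$ is either disjoint from $\hat I$ or contained in $F(I)$. All $\hat I$ lie in $\Sigma^+$.

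For $\sigma\le31r$ let $E_\sigma$ be the union of the $\hat J$ with $|J|\le\sigma$. Let $5I$ be $I$ extended by $2|I|$ on each side. Every listed $I$ with $|I|\le\sigma$, selected or not, satisfies $|E_\sigma\cap5I|\ge|I|/2000$. Some subfamily of these intervals $5I$ has the same union and covers no point more than twice. Hence
\[
|\{i\in\Sigma\mid\rho(i)\le\sigma\}|\ll|E_\sigma|\ll\sum_{J\text{ selected},\ |J|\le\sigma}|J|.
\]
As $f(pd/\sigma)$ decreases in $\sigma$, partial summation gives
\begin{equation}\label{selected}
\sum_{i\in\Sigma}v(i)\ll\sum_{I\text{ selected}}|I|\,f(pd/|I|).
\end{equation}

Now treat the intervals $\hat I$ in the reverse order of selection. When treating $\hat I$, protect the maximal earlier intervals $\hat J\subset\hat I$; their union is $F(I)$. By Lemma \ref{spread}(a), each $\hat I$ still has all its rows and its original cyclic order when its turn comes. So $I$ is still wound. Put $m=|\hat I|\le32r$.

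If $m<1000$, then $F(I)$ is empty. As $I$ is not tame, two adjacent rows of it have bracket greater than $p/m$, and we make no move.

If $m\ge1000$, put $g=\lfloor p/(800m)\rfloor\ge2$. At most $p/400$ residues lie outside the open interval $(gm,p-m)$. By averaging, we can choose $z$ so that at most $m/400$ rows of $\hat I$ have such a residue $y_i$. A set along which $y_i$ strictly decreases is tame, so it omits at least $0.009m$ rows of $\hat I$. Of these, at least $0.006m$ are free. Lemma \ref{spread} produces at least $m/1000$ adjacent pairs with bracket at least $g$.

In both cases we obtain $\gg|I|$ pairs in $\hat I\setminus F(I)$ whose brackets $b$ satisfy $b-1\gg p/|I|$. The subsequent moves take place within $F(I)$ or outside $\hat I$, so they do not affect these pairs. Thus $\Sigma$ yields a constant multiple of the right side of (\ref{selected}). Apply Lemma \ref{local}.
\end{proof}

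\begin{proposition}\label{lowertheta}
$\sum\theta(c,c')\ll\log\dim L(\lambda)$.
\end{proposition}

\begin{proof}
Corollary \ref{simple} accounts for the small blocks. Consider a large block with $N\ge1$, and put $t=\min(N,r)$. If $t<1000$, then $\theta(c,c')=Nf(d)\ll f(d)$. Since $N\ge1$, some $a_k$ in the block is nonzero, and Corollary \ref{simple} accounts for such blocks too.

Let $t\ge1000$, and let $W$ be the set of rows in $[c-2r,c'+2r]$. If at least $t/100$ rows of $W$ have $v>0$, then
\[
\theta(c,c')\le tf(pd/r)\ll\sum_{i\in W}v(i).
\]
The sets $W$ have bounded overlap, so Proposition \ref{lowerv} accounts for these blocks.

Suppose that fewer than $t/100$ rows of $W$ have $v>0$. Then $v(c)=v(c')=0$, since otherwise $v$ would be positive on a whole segment. By Lemma \ref{triple}, the rows of $W$ with $v=0$ form a tame set. Put $q=\lfloor t/100\rfloor$. Let $A$ consist of the last $q$ of these rows that are $\le c$, and $B$ of the first $q$ that are $\ge c'$. Choose integers $\tilde x_i\equiv x_i\pmod p$ with $\tilde x_a-\tilde x_b=\br ab$ for $a\in A$, $b\in B$. By tameness this is possible, and these differences lie between $\br c{c'}=N+c'-c$ and $p$.

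Delete all other rows between $\min A$ and $\max B$. There are fewer than $c'-c+t/100$ of them. So, after the resulting shifts of the $\tilde x_i$,
\[
0.99N\le\tilde x_a-\tilde x_b\le p\qquad(a\in A,\ b\in B).
\]
Apply Lemma \ref{spread} to $A\cup B$ with $F=\varnothing$, $m=2q$, $z=\max_{b\in B}\tilde x_b+m+1$ and $g=\lfloor N/(2m)\rfloor$. We have $N/2<y_a\le y_b<p-m$ for all $a\in A$, $b\in B$. So all rows are free, and a set along which $y_i$ strictly decreases omits $A$ or $B$. We obtain at least $q/2-1\gg t$ pairs with bracket at least $g$, and $g-1\gg N/t$. Thus the segment of $c$ yields $\gg tf(dN/t)=\theta(c,c')$. Apply Lemma \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{lift} and \ref{formula}]
Propositions \ref{upper}, \ref{lowerv} and \ref{lowertheta} give
\[
\Theta(\lambda)\ll\log\dim L(\lambda)\le\ell(\lambda)\ll\Theta(\lambda).
\]
\end{proof}

\begin{proof}[Proof of (\ref{example})]
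The upper bound is Lemma \ref{cost}(i),(ii). For $t=1$ the lower bound is Corollary \ref{simple}. Otherwise put $q=\lfloor t/2\rfloor$ and $g=\lfloor a/q\rfloor$. For $u=1,\dots,q$, lower the row $k+1-u$ by $a-ug$, deleting the row $k+1$. These are moves because $a+q\le p$. They produce $q$ coefficients equal to $g$ at levels of depth at least $k/2$. Apply Corollary \ref{simple}.
\end{proof}

\section{Weight multiplicities}

Let $\lambda$ be restricted and $S=\sum\bar ka_k$. The module $L(\lambda)$ is a composition factor of a tensor product of $S$ copies of the natural module and its dual. So it has at most $e^{2f(S)}$ weights, and
\begin{equation}\label{count}
\log\wdeg L(\lambda)\ge\log\dim L(\lambda)-2f(S).
\end{equation}

\begin{proof}[Proof of Corollary \ref{bulk}]
Put $D=\log\dim L(\lambda)$. Corollary \ref{simple} gives $S\ll pD$. Hence $f(S)\le n+n\log(1+S/n)\le D/4$ if $D\ge Cn\log p$ with $C$ large. Apply (\ref{count}) and Theorem \ref{formula}.
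\end{proof}

Let $t(\lambda)$ be the least $t\ge0$ such that $\lambda$ is the sum of a weight in $\Omega_p$ and of columns of depth at most $t$.

\begin{lemma}\label{deep}
For restricted $\lambda$ one has $\wdeg L(\lambda)\ge2^{t(\lambda)-4}$.
\end{lemma}

\begin{proof}
Assume that $t=t(\lambda)\ge5$. The columns of depth at least $t-3$ add up to a weight $\lambda'\notin\Omega_p$, and one of them has depth at least $t$. If two of their levels differ by at least $2$, apply Corollary \ref{two}.

Otherwise $\lambda'=a\omega_k+b\omega_{k+1}$ with $a\ne0$, $a+b\ne p-1$ and $(a,b)\ne(1,0)$. Here $\bar k\ge t-1$ and $a_{k-2}=a_{k-1}=a_{k+2}=0$. By (L) we may lower the row $k$ by $1$, deleting the row $k+2$. The coefficients at the levels $k-1,k,k+1$ become $1,a-1,b$. If $b\ne0$, apply Corollary \ref{two}. If $b=0$, first repeat the move with $k-1$ in place of $k$, and then apply it.
\end{proof}

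\begin{lemma}\label{cancel}
Let $\lambda$ be restricted, with $u$ rows equal to $A$. Suppose that $\sum_{\lambda_i>A}(\lambda_i-A)$ and $\sum_{\lambda_i<A}(A-\lambda_i)$ are both at least $b\ge1$, and that $s=\lfloor u/b\rfloor\ge3$. Then $\wdeg L(\lambda)\ge(s-2)^b$.
\end{lemma}

\begin{proof}
Normalize so that $A=0$. Every weight $\eta$ of $L(\lambda)$ satisfies $\sum|\eta_i|\le\sum|\lambda_i|$. Choose $b$ disjoint groups of $s$ zero rows. For each group, transfer one unit from a positive entry of $\lambda$ to a row of the group, and one negative unit from a negative entry to another row of the group. The result $\eta$ has $\sum|\eta_i|=\sum|\lambda_i|$. It is a weight of $L(\lambda)$, since restricted simple modules of type $A$ have the same weights as the Weyl modules \cite{Su}.

Consider a composition factor with weight $\eta$ for the Levi subgroup with one factor $GL_s$ for each group. On each group its highest weight is nonzero and has sum zero. By the inequality above, it equals $(1,0,\dots,0,-1)$ there. The corresponding $GL_s$-module has a zero weight space of dimension at least $s-2$.
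\end{proof}

Fix a restricted $\lambda\notin\Omega_p$ with $n\ge5$, and put $R=\log\wdeg L(\lambda)$. By Theorem \ref{thin}, $R\ge\log2$. Write $\log^+x=\max(0,\log x)$.

\begin{lemma}\label{entropy}
Let $\mu=\sum b_k\omega_k\ne0$ be a sum of some columns of $\lambda$, and put $b=\pdeg\mu$.
\begin{itemize}
\item[(i)] If all levels of $\mu$ are at most $t\le n/2$, then $b\ll_pR+t$.
\item[(ii)] If all levels of $\mu$ are at most $N\le n$, then $\sum b_k\log\binom Nk\ll_pR+b+b\log^+(N/b)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $s(x)=\sum_{k\le x}kb_k$. Let $C_0$ be large in terms of $p$, and let $m$ be the largest integer in $[0,n]$ with $s(m/2)\ge C_0m$. We claim that
\begin{equation}\label{dense}
\sum_{k\le m/2}kb_k\log(m/k)\ll_pR.
\end{equation}
This is trivial for $m=0$. Otherwise keep only the first $m$ rows of $\lambda$, and compute depths and $S$ for $G_m$. Then $S\ge C_0m$. By Corollary \ref{simple}, the logarithm of the dimension is $\gg_pE=\sum a_kf_m(\bar k)$, and $E\ge S\log2$. Since $f_m(S)/S\to0$ as $S/m\to\infty$, inequality (\ref{count}) and Lemma \ref{moves} give $E\ll_pR$ for large $C_0$. This implies (\ref{dense}).

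By the choice of $m$, we have $s(x)\le3C_0x$ for $m/2<x\le n/2$. Together with (\ref{dense}) this proves (i). For (ii), note that
\[
\sum b_k\log\binom Nk\le b+\sum kb_k\log(N/k)=b+\int_1^Ns(x)\,\frac{dx}x.
\]
The range $x\le m/2$ contributes $\ll_pR$ by (\ref{dense}), and the range $x>n/2$ contributes at most $b$. On the rest, $s(x)\le\min(3C_0x,b)$, which gives at most $3C_0b+b\log^+(N/b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wdeg}]
Given a decomposition, $L(\lambda)$ is a composition factor of the tensor product of $L(\tau)$ and the exterior powers corresponding to the columns of $\mu$ and $\nu$. Omit the factors for $\nu$. Every weight of what remains is conjugate to one supported on the first $N$ rows. Since $\wdeg L(\tau)=1$, its multiplicity is at most $\prod\binom Nk^{b_k}$. This proves the upper bound.

For the lower bound we may assume that $\lambda\notin\Omega_p$. Choose $\tau$ as in the definition of $t(\lambda)$. By duality, assume that $\tau=0$ or that its least level $k_0$ is at most $n/2$. Write $\lambda-\tau=\mu+\nu$, where $\mu$ has the levels $\le n/2$ and $\nu$ the others. Put
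\[
b=\pdeg\mu,\quad b'=\pdeg\nu^*,\quad D=\pdeg(\tau+\mu),\quad N=\min(n,D),\quad e=\min(D,b').
\]
Lemmas \ref{deep} and \ref{entropy}(i) give $b,b'\ll_pR$. We claim that
\begin{equation}\label{logs}
b\log^+(N/b)\ll_pR,\qquad e\log^+(n/e)\ll_pR,
\end{equation}
where a term with $b=0$ or $e=0$ is read as $0$. In each case we may assume that the ratio under the logarithm is large in terms of $p$.

For the first inequality, $N/2\le\pdeg\tau\le2pk_0$. The rows $b+1,\dots,k_0$ are equal, and there are at least $N/(8p)$ of them. The two sums in Lemma \ref{cancel} are $b$ and at least $n-k_0\ge b$, so that lemma applies.

For the second, the levels of $\tau+\mu$ are at most $\min(D,n/2+1)$, and those of $\nu$ are at least $\max(n-b',n/2)$. So at least $n/4$ equal rows lie between them. The two sums are now $D$ and $b'$, and Lemma \ref{cancel} applies again.

If $D\ge b'$, use the decomposition $\lambda=\tau+\mu+\nu$. If $D<b'$, use $\lambda^*=0+\nu^*+(\tau+\mu)^*$. In either case Lemma \ref{entropy}(ii), applied to $\lambda$ and to $\lambda^*$, and (\ref{logs}) give $\log w(\lambda)\ll_pR$.
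\end{proof}

\begin{proof}[Proof of Corollary \ref{systems}]
By \cite[Lemma 4.1]{BOS}, the sum of the coefficients of a highest weight in the system is at most some $\delta$. Write these highest weights as $\sum p^j\lambda^{(j)}$ with all $\lambda^{(j)}$ restricted.

Suppose that the numbers $t(\lambda^{(j)})$ are bounded. Then each module is a composition factor of the tensor product of a module $L(\sum p^j\tau_j)$, with $\tau_j\in\Omega_p$, and boundedly many twisted exterior powers of bounded depth. By Theorem \ref{thin}, its weight multiplicities are bounded by a polynomial in $n$.

Otherwise, given a large $n$, choose a module in the system with some $t(\lambda^{(j)})\ge n$. Its highest weight has at most $\delta+1$ runs of equal rows. Put $q=\lfloor n/(\delta+1)\rfloor$. Delete rows until $n$ remain, never deleting from a run of length at most $q$. The result is the highest weight of a module in $\Phi_n$, with the same nonzero coefficients. Adjacency of their levels and depths less than $q$ are unchanged. So its $j$th digit has $t\ge q$. By Lemma \ref{deep} and Steinberg's theorem, this module has a weight of multiplicity at least $2^{q-4}$.
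\end{proof}

\end{document}
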